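\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
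\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\inv}{inv}

\title[Minimal rank growth in anticyclotomic towers]{Minimal rank growth of CM abelian varieties in anticyclotomic towers over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Mordell--Weil rank of a $p$-ordinary CM abelian variety grows no faster than parity requires in anticyclotomic towers. The base field is any number field, and any Artin twist is allowed. For almost all characters of the tower, each irreducible constituent of the associated representation of $G_\Q$ contributes at most one to the rank, and contributes nothing unless it is symplectic. The result holds for every $\Z_p^d$-extension of Hecke type, and gives the expected upper bound in Mazur's growth number problem for these varieties and towers. For CM elliptic curves it matches the lower bound of Mazur and Rubin for Selmer ranks in nonabelian extensions. The proof rests on a linear independence theorem for $p$-adic heights.
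\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The result}
Fix a prime $p$ and an embedding $\Qb\subset\Qpb$. Number fields are subfields of $\Qb$. Representations have coefficients in $\Qpb$ unless we say otherwise, and $V(A)=T_pA\otimes\Qpb$. An abelian variety is called \emph{CM} if it has complex multiplication over $\Qb$. It need not be simple.

Let $K_\infty/K$ be a $\Z_p^d$-extension of a number field, with group $\Gamma$, and put $\Lambda=\Z_p[[\Gamma]]$. A statement holds for \emph{almost all $\chi$} if there is a nonzero $f\in\Lambda$ such that it holds for all finite-order characters $\chi$ of $\Gamma$ with $\chi(f)\ne0$. For $d=1$ this means all but finitely many $\chi$.

A $\Z_p$-linear map $\eta\colon\Gamma\to\Qpb$ is an id\`ele class character of $K$, through the reciprocity map. It has unique coefficients $c_\tau\in\Qpb$ such that
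\begin{equation}\label{eq:coeff}
\eta(\rec u)=\sum_{\tau\colon K\to\Qb}c_\tau\log_p\tau(u),\qquad u\in(\cO_K\otimes\Z_p)^\times .
\end{equation}
They determine $\eta$, because the class group is finite. We call $\eta$ \emph{algebraic} if all $c_\tau$ lie in $\Qb$. We say that $K_\infty/K$ is \emph{of Hecke type} if it has a nonzero algebraic $\eta$.

This property is preserved by finite base change. It holds for the anticyclotomic $\Z_p$-extension of an imaginary quadratic field, and for the full and the $\wp$-anticyclotomic extensions of a CM field. It also holds for a dense set of anticyclotomic $\Z_p$-extensions of a CM field: take $c_\tau=\tau(a)$ with $a\neq0$ purely imaginary.

Let $M$ be an irreducible representation of $G_\Q$ occurring in $V(\cA)$ for an abelian variety $\cA/\Q$. Its \emph{rank} $r(M)$ is the dimension of the piece of $\cA(\Q)\otimes\Qpb$ cut out by an idempotent with image $M$; see \S\ref{subsec:rank}. We call $M$ \emph{symplectic} if it has a nondegenerate equivariant alternating pairing with values in $\Qpb(1)$.

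\begin{maintheorem}
Let $A$ be a CM abelian variety over a number field $K$, potentially ordinary at all primes above $p$. Let $\rho$ be an Artin representation of $G_K$, and let $K_\infty/K$ be a $\Z_p^d$-extension of Hecke type. For almost all $\chi$, every irreducible constituent $M$ of
\[
W_{\rho,\chi}=\Ind_K^\Q\bigl(V(A)\otimes\rho^\vee\otimes\chi^{-1}\bigr)
\]
has the following properties.
\begin{enumerate}
\item $r(M)\le1$.
\item If $r(M)=1$, then $M$ is symplectic.
\item If $r(M)=1$, then $\sum_\tau c_\tau=0$ for every algebraic $\eta$. Equivalently, every such $\eta$ vanishes on the id\`eles of $\Q$.
\end{enumerate}
In particular, $\dim\Hom_{G_K}(\rho\otimes\chi,\,A(\Qb)\otimes\Qpb)$ is at most the number of symplectic constituents of $W_{\rho,\chi}$, counted with multiplicity.
\end{maintheorem}

So $r(M)$ is the least non-negative integer of its parity. The parity conjecture would then give $r(M)=1$ exactly for the symplectic constituents of root number $-1$.

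Here is the theorem in the setting of Mazur's conjecture \cite[\S18]{Maz84}, after a base change. We write $j$ for complex conjugation.

\begin{corollary}\label{cor:ell}
Let $E/\Q$ be an elliptic curve with CM by $k$, and let $p$ split in $k$. Let $K$ be an imaginary quadratic field with anticyclotomic $\Z_p$-extension $K_\infty=\bigcup K_n$. Let $F/\Q$ be a finite Galois extension with $F\cap K_\infty=K$, and put $G=\Gal(F/K)$. Suppose that $k=K$ or $k\not\subset F$, and put $\delta=2$ or $\delta=1$ respectively. Then
\[
\rk E(FK_n)\ \le\ \delta\,p^n\sum_{\rho^j\cong\rho^\vee}\dim\rho\ +\ O(1),
\]
where $\rho$ runs over the irreducible representations of $G$.
\end{corollary}

For $F=K$ the leading coefficients are Mazur's growth numbers $2$ and $1$. The next result compares the bound with a known lower bound for nonabelian $G$.

\begin{corollary}\label{cor:MR}
In Corollary~\ref{cor:ell}, suppose that $p$ is odd, $G$ is a $p$-group and $k\ne K$. Let $G^+$ be the centraliser of $j$ in $G$. Then
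\[
\rk E(FK_n)\le[G:G^+]\,p^n+O(1).
\]
Suppose also that $E$ has good reduction at $p$, that each bad prime splits in $K$ or is unramified in $F/K$, and that the $p^\infty$-Selmer group of $E/K$ has odd corank. If the $p$-primary Tate--Shafarevich groups of $E/FK_n$ are finite, then $\rk E(FK_n)=[G:G^+]\,p^n+O(1)$.
\end{corollary}

\begin{corollary}\label{cor:BD}
Let $K$ be a CM field, and let $\wp\mid p$ be a prime of its real subfield. Let $K_\infty$ be the full anticyclotomic extension of $K$, or its largest $\Z_p^d$-subextension unramified outside $\wp$. Let $A/K$ be potentially ordinary above $p$, with an action over $K$ of a CM field $k\subset\Qb$ of degree $2\dim A$. For almost all $\chi$, the $\chi$-eigenspace of $(A(K_\infty)\otimes\Q)\otimes_k\Qpb$ has dimension at most one.
\end{corollary}

For self-dual $A$ of root number $-1$, under some further hypotheses, Burungale and Disegni show that this eigenspace is nonzero for almost all $\wp$-anticyclotomic $\chi$ \cite[Theorem~1.1]{BD}. It then has dimension exactly one. This is what their Conjecture~1 predicts at characters of finite order.

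\subsection{Why the problem was hard}
The classical proofs show that a twisted $L$-function vanishes to order at most one, and then apply an Euler system. Over a general base field there are three obstacles.
\begin{enumerate}[label=(\alph*)]
\item The twisted $L$-functions have arbitrarily large degree, so the families are too short for the usual averaging arguments.
\item For nonabelian $\rho$ they are not known to be automorphic.
\item No substitute for Heegner points is available to explain a zero forced by the root number.
\end{enumerate}
We work directly with the rational points whose number is to be bounded.

\subsection{The idea in one paragraph}
At almost all $\chi$ the Selmer group deforms along the tower. This forces the $p$-adic height attached to $\eta$ to vanish on the $\chi$-part of the Mordell--Weil group. After restriction of scalars to $\Q$, that height becomes a single local height, attached to a N\'eron--Severi class with coefficients $c_\tau$. On a CM abelian variety, we show that independent classes have $\Qb$-linearly independent local heights at any point generating a dense subgroup. So the class itself is zero. This is an identity between linear maps on Tate modules, and it cannot hold if some constituent has rank two.

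\subsection{Plan of the paper}
Section~\ref{sec:history} reviews earlier work and Section~\ref{sec:overview} lists the steps of the proof. Section~\ref{sec:reps} contains the representation theory. Sections~\ref{sec:local} and~\ref{sec:trans} define local heights and prove their independence. Section~\ref{sec:vanish} proves the vanishing of global heights. These are combined in Sections~\ref{sec:identity} and~\ref{sec:proof}. Section~\ref{sec:remarks} gives a further application and discusses the hypotheses.

\subsection*{What is assumed and what is proved}
The Main Theorem is unconditional. Its two deep inputs are Faltings' theorem on Tate modules and the $p$-adic analytic subgroup theorem. It bounds Mordell--Weil ranks from above. It constructs no points, and it bounds Selmer coranks only when Tate--Shafarevich groups are finite. Extensions that are not of Hecke type are not treated.

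\section{History of the problem and origin of the methods}\label{sec:history}

\subsection{Growth numbers}
By Mazur's control theorem \cite{Maz72}, the Selmer corank of an ordinary abelian variety in a $\Z_p$-extension has the form $ap^n+O(1)$. The integer $a$ is the \emph{growth number}, and the problem is to determine it. For an elliptic curve over $\Q$ and an imaginary quadratic field, Mazur conjectured that $a=0$ unless the tower is anticyclotomic and the sign is $-1$. In that case $a$ should be $2$ if the curve has CM by the field, and $1$ otherwise \cite[\S18]{Maz84}. Recent work on the other $\Z_p$-extensions includes \cite{GHKL,KL,Lim}. In \cite{KL} the non-vanishing of a $p$-adic height is a hypothesis.

\subsection{Anticyclotomic towers}
For curves with CM by the base field, the analytic input is due to Greenberg \cite{Gre} and Rohrlich \cite{Roh}. Agboola and Howard \cite{AH} determined the Selmer groups at ordinary primes, and \cite{BKNO} treats ramified primes. For the other elliptic curves over $\Q$ the input comes from Vatsal \cite{Vat} and Cornut \cite{Cor}, extended to totally real fields in \cite{CV}. For Hecke characters of CM fields there are the non-vanishing theorems of Hida \cite{Hida} and Hsieh \cite{Hsieh}, and the work \cite{BD}. All these results concern abelian twists over a CM field.

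Lower bounds are known in greater generality. Mazur and Rubin \cite{MR} obtained the bound $[G:G^+]$ for Selmer coranks in nonabelian extensions by a parity argument. We know of no earlier matching upper bound for arbitrary $G$.

\subsection{$p$-adic heights}
We use the canonical height of Mazur and Tate \cite{MT}. The principle that universal norms lie in its kernel goes back to them, to Schneider \cite{Sch} and to Perrin-Riou \cite{PR}. Nekov\'a\v{r} \cite[Ch.~11]{Nek} describes the height as the obstruction to a first-order deformation. Section~\ref{sec:vanish} is a direct proof of the case we need. Sums of conjugate local heights weighted by an id\`ele class character, as in \eqref{eq:height}, also occur in quadratic Chabauty; see \cite{BBBM}, and \cite{Ngu} for characters vanishing on the id\`eles of $\Q$.

\subsection{Transcendence}
Bertrand \cite{Ber} proved the non-vanishing of $p$-adic heights on CM elliptic curves. The use of complex multiplication to bring heights within reach of transcendence methods is his idea. The $p$-adic form of W\"ustholz's analytic subgroup theorem was proved by Matev \cite{Mat} and by Fuchs and Pham \cite{FP}. It is applied to $p$-adic logarithms of rational points in \cite{BSW}. The special role of antisymmetric homomorphisms for extensions by $\Gm$ was found by Jacquinot and Ribet \cite{JR}.

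\subsection{What is new here}
Theorem~\ref{thm:trans} determines all linear relations among local heights on an ordinary CM abelian variety. A non-vanishing statement would not suffice, because anticyclotomic heights do vanish on nonzero Mordell--Weil components. The second new ingredient is Theorem~\ref{thm:identity}, which turns this vanishing into a bound on the rank.

\section{Overview of the proof}\label{sec:overview}
\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item \emph{One point.} We package the Mordell--Weil group as a single point $x$ on an abelian variety $B/\Q$. Then $r(M)$ is the multiplicity of $M$ in $V(B)$. (Lemma~\ref{lem:universal}.)
\item \emph{One operator.} The coefficients $c_\tau$ define an operator $c$. For almost all $\chi$ it preserves each $M$ and is nonzero on it. (Lemma~\ref{lem:c}.)
\item \emph{Independence.} The local height of $x$ for a map $\varphi\colon B\to B^\vee$ is zero only if $\varphi$ is antisymmetric. (Theorem~\ref{thm:trans}.)
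\item \emph{Vanishing.} For almost all $\chi$, the height attached to $\eta$ vanishes on the $\chi$-part. (Proposition~\ref{prop:vanish}.)
\item \emph{The identity.} Every composite $V(B)\to M\xrightarrow{c}M\to V(B)$ with equivariant outer maps is anti-self-adjoint. This forces multiplicity at most one. (Sections~\ref{sec:identity} and~\ref{sec:proof}.)
\end{enumerate}

\section{Ranks of Galois representations and the operator $c$}\label{sec:reps}

\subsection{The rank of a constituent}\label{subsec:rank}
For abelian varieties $\cA,\cA'$ over $\Q$, Faltings \cite{Fal} proved that $V(\cA)$ is semisimple and that
\begin{equation}\label{eq:faltings}
\Hom_\Q(\cA,\cA')\otimes\Qpb=\Hom_{G_\Q}(V(\cA),V(\cA')).
\end{equation}
So a subrepresentation $M\subset V(\cA)$ is the image of an idempotent $e\in\End_\Q(\cA)\otimes\Qpb$. Put
\[
r(M)=\dim e\,(\cA(\Q)\otimes\Qpb).
\]
By \eqref{eq:faltings}, an isomorphism $eV(\cA)\cong e'V(\cA')$ and its inverse are induced by combinations of homomorphisms. Hence $r(M)$ depends only on the isomorphism class of $M$. It is additive in direct sums.

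\begin{lemma}\label{lem:mult}
For an abelian variety $A/K$ and an Artin representation $\varrho$ of $G_K$,
\[
\dim\Hom_{G_K}(\varrho,A(\Qb)\otimes\Qpb)=r\bigl(\Ind_K^\Q(V(A)\otimes\varrho^\vee)\bigr).
\]
\end{lemma}
\begin{proof}
We may assume that $\varrho$ is an irreducible representation of $\Delta=\Gal(L/K)$. The geometric points and the Tate module of $\Res_{L/K}A$ are those of $A$ tensored with $\Z[\Delta]$. On this factor $G_K$ acts by one regular representation, and $\Delta$ acts through endomorphisms by the other. A primitive idempotent of $\Qpb[\Delta]$ of type $\varrho$ therefore cuts out $V(A)\otimes\varrho^\vee$ from the Tate module and $(A(\Qb)\otimes\varrho^\vee)^{G_K}$ from the $K$-points. Now apply $\Res_{K/\Q}$.
\end{proof}

\begin{lemma}\label{lem:universal}
Let $\cA/\Q$ be an abelian variety. There are an abelian subvariety $B$ of a power of $\cA$, defined over $\Q$, and a point $x\in B(\Q)$ such that $\Z x$ is Zariski dense in $B$ and the following holds. For each irreducible $M\subset V(\cA)$, the multiplicity of $M$ in $V(B)$ is $r(M)$.
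\end{lemma}
\begin{proof}
Let $x\in\cA^n(\Q)$ be a point whose coordinates span $\cA(\Q)\otimes\Q$. Let $B$ be the identity component of the Zariski closure of $\Z x$. Replace $x$ by a nonzero multiple lying in $B$. The map
\[
\Hom_\Q(B,\cA)\otimes\Q\to\cA(\Q)\otimes\Q,\qquad f\mapsto f(x),
\]
is injective by density. The coordinate projections show that it is surjective. It commutes with $\End_\Q(\cA)$, so \eqref{eq:faltings} gives $e(\cA(\Q)\otimes\Qpb)\cong\Hom_{G_\Q}(V(B),M)$.
\end{proof}

\subsection{The operator $c$}
Let $A/K$ be an abelian variety, and let $\eta\ne0$ have coefficients $c_\tau$. If $L/K$ is finite, the restriction of $\eta$ to $G_L$ has coefficient $c_{\tau|K}$ at an embedding $\tau$ of $L$. We again write this as $c_\tau$.

Identify the embeddings of $K$ with coset representatives for $G_\Q/G_K$. Then
\[
W_\chi:=\Ind_K^\Q(V(A)\otimes\chi^{-1})=\bigoplus_\tau W_\tau,\qquad W_\tau=\tau\cdot(V(A)\otimes\chi^{-1}).
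\]
The group $G_\Q$ permutes the summands transitively. Let $c$ be the linear operator acting on $W_\tau$ by the scalar $c_\tau$. It is usually not $G_\Q$-equivariant.

\begin{lemma}\label{lem:c}
For almost all $\chi$, the operator $c$ commutes with $\End_{G_\Q}(W_\chi)$. For such $\chi$, every nonzero subrepresentation $M\subset W_\chi$ satisfies
\[
cM\subset M,\qquad c|_M\ne0,\qquad \operatorname{tr}(c|_M)=\frac{\dim M}{[K:\Q]}\sum_\tau c_\tau .
\]
\end{lemma}
\begin{proof}
Let $\widetilde K$ be the Galois closure of $K/\Q$. For $g\in G_{\widetilde K}$, let $\gamma_\tau(g)$ be the image of $\tau^{-1}g\tau$ in $\Gamma$. Reciprocity is Galois equivariant, so
\[
\eta(\gamma_\tau(\rec u))=\sum_{\iota\in\Gal(\widetilde K/\Q)}c_{\iota\tau}\log_p\iota(u).
\]
The coefficient at $\iota=1$ is $c_\tau$. Hence, if $c_\tau\ne c_{\tau'}$, there is a $g\in G_{\widetilde K}$ with $\gamma:=\gamma_\tau(g)\gamma_{\tau'}(g)^{-1}\ne1$.

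The eigenvalues of $g$ on $W_\tau$ are the numbers $\chi(\gamma_\tau(g))^{-1}a$, where $a$ is an eigenvalue of $\tau^{-1}g\tau$ on $V(A)$. If $\Hom_{G_{\widetilde K}}(W_\tau,W_{\tau'})\ne0$, then $g$ has a common eigenvalue on the two spaces. So $\chi(\gamma)$ lies in a finite set independent of $\chi$. Choose a nonzero $R\in\Z_p[X]$ vanishing on this set. Then $R(\gamma)\ne0$ in $\Lambda$, since $\gamma$ has infinite order.

Thus, for almost all $\chi$, we have $\Hom_{G_{\widetilde K}}(W_\tau,W_{\tau'})=0$ whenever $c_\tau\ne c_{\tau'}$. Every equivariant endomorphism then preserves the eigenspaces of $c$. This proves the first claim.

Let $e$ be an equivariant projector onto $M$. It commutes with $c$, so $cM\subset M$. Suppose $cM=0$. Then $M$ projects to zero in some $W_\tau$, since $\eta\neq0$. By transitivity it projects to zero in all of them, which is absurd. Finally, the projectors $\pi_\tau$ onto the $W_\tau$ are conjugate under $G_\Q$ and sum to $1$. So $\operatorname{tr}(e\pi_\tau)=\dim M/[K:\Q]$ for every $\tau$, which gives the trace formula.
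\end{proof}

\section{Canonical local heights}\label{sec:local}

\subsection{The formal splitting}
Let $F/\Q_p$ be finite, with ring of integers $\cO$ and maximal ideal $\fm$. Let $B/\cO$ be an abelian scheme with ordinary special fibre. Let $G/\cO$ be an extension of $B$ by a split torus $T$. Hats denote formal groups.

\begin{lemma}\label{lem:split}
There is a unique $s_G\in\Hom(\widehat G,\widehat T)\otimes\Q$ restricting to the identity on $\widehat T$. It commutes with homomorphisms between such extensions, and with finite extension of $F$.
\end{lemma}
\begin{proof}
The groups $\widehat T$, $\widehat B$ and hence $\widehat G$ are $p$-divisible of multiplicative type. By Cartier duality, the functor $V_p(\,\cdot\,)(-1)$ is fully faithful from such groups, up to isogeny, to unramified representations. Frobenius acts trivially on $V_p(\widehat T)(-1)$. Its eigenvalues on $V_p(\widehat B)(-1)$ are Weil numbers of nonzero weight, so none is a root of unity. The only equivariant retraction is therefore the projection onto the $1$-eigenspace of Frobenius. The compatibilities follow from this description.
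\end{proof}

For a character $\xi$ of $T$, put $\omega_\xi=s_G^*(d\xi/\xi)$. This is an invariant differential on $G_F$ extending $d\xi/\xi$. For $g\in G(\cO)$ put
\begin{equation}\label{eq:ell}
\ell_\xi(g)=\langle\omega_\xi,\log_Gg\rangle=\tfrac1n\log_p\xi(s_G(ng)),
\end{equation}
where $n\ge1$ is such that $ng\in\widehat G(\fm)$.

Let $\cP$ be the Poincar\'e $\Gm$-torsor over $B\times B^\vee$. Its fibre over $y\in B^\vee(\cO)$ is an extension $G_y$ of $B$ by $\Gm$. Applying \eqref{eq:ell} to each $G_y$, with $\xi=\mathrm{id}$, defines a function $\ell\colon\cP(\cO)\to F$.

\begin{lemma}\label{lem:sym}
The function $\ell$ is additive for both partial group laws of $\cP$. It is unchanged if the roles of $B$ and $B^\vee$ are exchanged.
\end{lemma}
\begin{proof}
Additivity on $G_y$ is clear. The other law is a homomorphism $G_y\times_BG_{y'}\to G_{y+y'}$ that multiplies the two toric coordinates. So additivity for it follows from Lemma~\ref{lem:split}.

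Let $\ell'$ be the function obtained by exchanging the roles. As $B$ is ordinary, the formal biextension $\widehat\cP$ of $(\widehat B,\widehat B^\vee)$ has a trivialisation $t\colon\widehat\cP\to\widehat{\mathbb G}_m$ \cite[\S1.9 and \S5.11]{MT}. For $y\in\widehat B^\vee(\fm)$, its restriction to $\widehat G_y$ is a retraction, hence equals $s_{G_y}$. So $\ell=\log_p\circ\,t$ on $\widehat\cP(\fm)$, and the same holds for $\ell'$. The difference $\ell-\ell'$ descends to a biadditive map $B(\cO)\times B^\vee(\cO)\to F$. This map vanishes on a product of subgroups of finite index, so it is zero.
\end{proof}

\subsection{Local heights of algebraic points}
Let $\cL\subset\Qpb$ be the $\Qb$-span of $1$ and the numbers $\log_pa$, where $a\in\Qb$ is a unit in $\Qpb$. Call an abelian variety $B/\Qb$ \emph{ordinary} if it has good ordinary reduction at the place given by $\Qb\subset\Qpb$.

For $x\in B(\Qb)$ and $y\in B^\vee(\Qb)$, choose $z\in\cP(\Qb)$ above $(x,y)$ and integral at this place. Put
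\[
\theta_B(x,y)=\ell(z)\ \in\ \Qpb/\cL .
\]
This does not depend on $z$. By Lemmas~\ref{lem:split} and~\ref{lem:sym}, it is biadditive and satisfies
\begin{equation}\label{eq:theta}
\theta_{B'}(fx,y')=\theta_B(x,f^\vee y'),\qquad\theta_B(x,y)=\theta_{B^\vee}(y,x)
\end{equation}
for homomorphisms $f\colon B\to B'$. We extend $\theta$ bilinearly to points with coefficients in $\Qb$, and $f\mapsto f^\vee$ linearly to homomorphisms with coefficients in $\Qb$.

\section{Linear independence of local heights}\label{sec:trans}

We use the $p$-adic analytic subgroup theorem in the following form.

\begin{theorem}[{\cite{Mat}, \cite[Theorem~2.2]{FP}}]\label{thm:AST}
Let $\mathcal G$ be a commutative algebraic group over $\Qb$, and let $\mathfrak v\subset\Lie\mathcal G$ be a nonzero $\Qb$-subspace. Let $\gamma\in\mathcal G(\Qb)$ lie in the domain of the $p$-adic logarithm, with $0\ne\log\gamma\in\mathfrak v\otimes\mathbb C_p$. Then $\gamma$ lies in an algebraic subgroup $H\subset\mathcal G$ over $\Qb$ with $\Lie H\subset\mathfrak v$.
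\end{theorem}

The domain of the logarithm contains every compact subgroup of points over a finite extension of $\Q_p$.

\begin{theorem}\label{thm:trans}
Let $B/\Qb$ be an ordinary CM abelian variety, and let $x\in B(\Qb)$ generate a Zariski dense subgroup. For $\varphi\in\Hom(B,B^\vee)\otimes\Qb$,
\[
\theta_B(x,\varphi x)=0\quad\Longleftrightarrow\quad\varphi+\varphi^\vee=0 .
\]
\end{theorem}
\begin{proof}
By \eqref{eq:theta} we have $\theta_B(x,\varphi x)=\theta_B(x,\varphi^\vee x)$. This gives the implication from right to left. For the converse, assume $\theta_B(x,\varphi x)=0$, and put $X=\Hom(B,B^\vee)$.

\emph{Step 1: moving $\varphi$ to one half of $X\otimes\Qb$.} The centre $Z$ of $\End(B)\otimes\Q$ is a product of CM fields. Let $\Phi$ be the set of homomorphisms $\sigma\colon Z\to\Qb$ occurring in the invariant differentials of $B$. Since $B$ is CM, exactly one of $\sigma$ and $\bar\sigma$ lies in $\Phi$. Decompose
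\[
X\otimes\Qb=\bigoplus_\sigma X_\sigma,\qquad X_\sigma=\{\psi:\ \beta^\vee\psi=\sigma(\beta)\psi\text{ for all }\beta\in Z\}.
\]
The Rosati involution is complex conjugation on $Z$, so $\beta^\vee\psi=\psi\bar\beta$ for all $\psi\in X$. For $\psi\in X_\sigma$ this gives
\[
\beta^\vee\psi^\vee=\psi^\vee\bar\beta=(\bar\beta^\vee\psi)^\vee=\bar\sigma(\beta)\psi^\vee .
\]
So transposition exchanges $X^+=\bigoplus_{\sigma\in\Phi}X_\sigma$ and $X^-=\bigoplus_{\sigma\notin\Phi}X_\sigma$. Write $\varphi=\varphi^++\varphi^-$. Replacing $\varphi$ by $(\varphi^+)^\vee+\varphi^-$ changes neither $\theta_B(x,\varphi x)$ nor $\varphi+\varphi^\vee$. We may therefore assume $\varphi\in X^-$, and we will show that $\varphi=0$.

\emph{Step 2: an auxiliary group.} Let $T$ be the torus with character group $X$. Let $G$ be the extension of $B$ by $T$ whose pushout along $\psi\in X$ is $G_{\psi(x)}$. Choose $g\in G(\Qb)$ above $x$, integral at the fixed place. Extend $\psi\mapsto\omega_\psi$ linearly to $X\otimes\Qb$. Our assumption says that
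\begin{equation}\label{eq:linform}
\langle\omega_\varphi,\log_Gg\rangle=\beta_0+\sum_{i=1}^m\beta_i\log_pa_i ,
\end{equation}
with algebraic $\beta_i$ and algebraic $a_i$ that are units in $\Qpb$.

The group $G$ has no nontrivial affine quotient. Indeed, $T$ surjects onto any such quotient, because the cokernel is both affine and proper. So the quotient is a torus, and it suffices to consider characters of $G$. If one restricts to $\psi\in X$, then $G_{\psi(x)}$ splits, so $\psi(x)=0$. By density $\psi=0$. The character then factors through $B$ and is trivial.

\emph{Step 3: $\omega_\varphi$ is defined over $\Qb$.} Choose $\alpha\in Z\cap\End(B)$ such that the numbers $\sigma(\alpha)$ are pairwise distinct. The pullback $\alpha^*G$ is classified by $\psi\mapsto(\alpha^\vee\psi)(x)$. Hence $\alpha$ lifts to an endomorphism $\alpha_G$ of $G$ over $\Qb$, acting on $X$ by $\psi\mapsto\alpha^\vee\psi$. Lemma~\ref{lem:split} gives $\alpha_G^*\omega_\psi=\omega_{\alpha^\vee\psi}$.

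Consider the exact sequence of invariant differentials over $\Qb$,
\[
0\to\Omega_B\to\Omega_G\to X\otimes\Qb\to0 .
\]
Let $\sigma\notin\Phi$. Then $\sigma(\alpha)$ is not an eigenvalue of $\alpha^*$ on $\Omega_B$. So the $\sigma(\alpha)$-eigenspace of $\alpha_G^*$ maps isomorphically onto $X_\sigma$, and this remains true over $\Qpb$. For $\psi\in X_\sigma$, the form $\omega_\psi$ is an eigenvector lifting $\psi$. Hence it lies in $\Omega_G$. Since $\varphi\in X^-$, we conclude that $\omega_\varphi\in\Omega_G$.

\emph{Step 4: transcendence.} Suppose $\varphi\ne0$. Put $\mathcal G=G\times\Gm^m\times\mathbb G_a$ and $\gamma=(g,a_1,\dots,a_m,1)$. Let $\mathfrak v\subset\Lie\mathcal G$ be the kernel of
\[
\omega_\varphi-\sum_i\beta_i\,dt_i/t_i-\beta_0\,dz .
\]
It is defined over $\Qb$ by Step 3. By \eqref{eq:linform}, its extension to $\mathbb C_p$ contains $\log\gamma$, whose last coordinate is $1$. Let $H$ be the identity component of the subgroup given by Theorem~\ref{thm:AST}.

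The group $H$ contains a nonzero multiple of $\gamma$, so it surjects onto $B$. Hence $\mathcal G/H$ is affine. By Step 2 the map $G\to\mathcal G/H$ is trivial, so $\Lie G\subset\mathfrak v$. This means $\omega_\varphi=0$. Restricting to $T$ gives $\varphi=0$, a contradiction.
\end{proof}

\section{Global heights along the tower}\label{sec:vanish}

In this section and the next we assume the following.
\begin{itemize}
\item[$(*)$] The field $K$ is totally imaginary. The variety $A/K$ has good reduction everywhere and is ordinary above $p$.
\end{itemize}
The present section uses neither complex multiplication nor the algebraicity of $\eta$.

\subsection{The height attached to $\eta$}
Let $L/K$ be finite and $Q\in A^\vee(L)$. Then $G_Q$ is an extension of $A$ by $\Gm$ over $\cO_L$. Since the class group is finite, every $P\in A(L)\otimes\Qb$ lifts to some $g\in G_Q(\cO_L)\otimes\Qb$. For $v\mid p$ let $u_v\in\cO_{L_v}^\times\otimes\Qb$ be the image of $g$ under the splitting of Lemma~\ref{lem:split}. Put
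\begin{equation}\label{eq:height}
h_\eta(P,Q)=\sum_{v\mid p}\eta(\rec_vu_v)=\sum_{\tau\colon L\to\Qb}c_\tau\,\ell(\tau g).
\end{equation}
This is independent of $g$, because $\eta\circ\rec$ kills global units. It is the height of \cite{MT}.

\begin{proposition}\label{prop:vanish}
The following holds for almost all $\chi$. Let $L$ be the fixed field of $\ker\chi$. Then $h_\eta(P,Q)=0$ for all $P$ in the $\chi$-eigenspace of $A(L)\otimes\Qb$ and all $Q\in A^\vee(L)$.
\end{proposition}

This follows from the next two lemmas. Let $\EE/\Q_p$ be a finite extension containing the values of $\chi$ and $\eta$ and the coefficients of $P$ and $g$. Let $G_{L,p}$ be the Galois group of the maximal extension of $L$ unramified outside $p$. Both $\chi$ and $\eta$ factor through $G_{K,p}$.

Put $V=T_pA\otimes\EE$. For $v\mid p$ let $V_v^+\subset V$ be the subspace coming from the formal group, and put $V_v^-=V/V_v^+$. For a representation $Y$ over $\EE$, let $Y_\eps=Y\otimes\EE[\eps]$, where $\eps^2=0$ and the action is twisted by $1+\eps\eta$.

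\subsection{Deforming Kummer classes}
\begin{lemma}\label{lem:lift}
For almost all $\chi$, the Kummer class $a\in H^1(G_{L,p},V)$ of every $P$ as above lifts to a class $\tilde a\in H^1(G_{L,p},V_\eps)$ whose image in $H^1(L_v,V^-_{v,\eps})$ is zero for all $v\mid p$.
\end{lemma}
\begin{proof}
For a finitely generated $\Lambda$-module $N$, let $G_{K,p}$ act on $N$ by the inverse of the tautological character. Let $T_v^-$ be the Tate module of the reduction of $A$ at $v$. Using continuous cochains, put
\[
C(N)=\operatorname{Cone}\Bigl(C^\bullet(G_{K,p},T_pA\otimes N)\to\bigoplus_{v\mid p}C^\bullet(K_v,T_v^-\otimes N)\Bigr)[-1].
\]
This is an exact functor of $N$ with finitely generated cohomology \cite[\S\S3.4, 4.2]{Nek}. The cohomology is bounded, since all the groups have $p$-cohomological dimension at most $2$. A finite free resolution of $N$ gives $C(N)\cong C(\Lambda)\otimes^{\mathbf L}_\Lambda N$.

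Choose a nonzero $f\in p\Lambda$ such that all $H^i(C(\Lambda))[1/f]$ are free over $\Lambda[1/f]$. The Tor spectral sequence then gives
\[
H^1(C(N))[1/f]=H^1(C(\Lambda))\otimes_\Lambda N[1/f].
\]
So the left side takes surjections in $N$ to surjections.

Suppose $\chi(f)\ne0$. After rescaling $\eps$, we may assume that $\eta$ has values in $\cO_\EE$. Let $\gamma\in\Gamma$ act on $N_1=\cO_\EE[\eps]$ by $\chi(\gamma)(1-\eps\eta(\gamma))$, and put $N_0=N_1/\eps N_1$. On these modules, inverting $f$ is the same as inverting $p$. Hence $H^1(C(N_1))[1/p]\to H^1(C(N_0))[1/p]$ is onto.

The $\chi$-eigenspace of $H^1(G_{L,p},V)$ is $H^1(G_{K,p},V\otimes\chi^{-1})$, and it contains $a$. Every local point has a nonzero multiple in the formal group, so $a$ dies in each $H^1(L_w,V_w^-)$. Restriction to an open subgroup is injective, so $a$ also dies in each $H^1(K_v,V_v^-\otimes\chi^{-1})$. Thus $a$ comes from $H^1(C(N_0))[1/p]$. Lift it to $H^1(C(N_1))[1/p]$ and restrict to $L$.
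\end{proof}

\subsection{The height as an obstruction}
\begin{lemma}\label{lem:obstruction}
If the Kummer class of $P$ has a lift $\tilde a$ as in Lemma~\ref{lem:lift}, then $h_\eta(P,Q)=0$ for all $Q\in A^\vee(L)$.
\end{lemma}
\begin{proof}
Put $U=T_pG_Q\otimes\EE$. This is an extension of $V$ by $\EE(1)$, unramified outside $p$. The Kummer class $b\in H^1(G_{L,p},U)$ of $g$ lifts $a$.

\emph{Global.} Put $U'=U_\eps/\eps\EE(1)$. This is the fibre product of $U$ and $V_\eps$ over $V$, so there are exact sequences
\[
0\to U'\to U\oplus V_\eps\to V\to0,\qquad 0\to\EE(1)\xrightarrow{\ \eps\ }U_\eps\to U'\to0 .
\]
By the first, there is a class $b'\in H^1(G_{L,p},U')$ mapping to $(b,\tilde a)$. Let $\partial$ be the connecting map of the second. Then $\partial b'\in H^2(G_{L,p},\EE(1))$, and global reciprocity gives
\begin{equation}\label{eq:recip}
\sum_{v\mid p}\inv_v(\partial b')=0 .
\end{equation}

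\emph{Local.} Fix $v\mid p$. We have $H^0(L_v,V)=H^0(L_v,V_v^-)=0$, because $A$ has finite torsion over $L_v$ and over its residue field. So the maps
\[
H^1(L_v,U')\to H^1(L_v,U\oplus V_\eps),\qquad H^1(L_v,V_v^+)\to H^1(L_v,V)
\]
are injective. Lemma~\ref{lem:split} decomposes $T_p\widehat G_Q\otimes\EE\subset U$ as $\EE(1)\oplus i(V_v^+)$, for an equivariant lift $i\colon V_v^+\to U$. Kummer theory on $\widehat G_Q$ gives
\[
b_v=[u_v]+i(a^+),
\]
where $[u_v]\in H^1(L_v,\EE(1))$ is the class of $u_v$, and $a^+\in H^1(L_v,V_v^+)$ maps to $a_v$.

By hypothesis, $\tilde a_v$ comes from a class $\tilde a^+\in H^1(L_v,V^+_{v,\eps})$. It reduces to $a^+$, by the second injectivity. By the first, $b'_v$ is the sum of the images in $H^1(L_v,U')$ of $[u_v]$ and of $i(\tilde a^+)\in H^1(L_v,U_\eps)$.

The map $\partial$ kills the second summand, since it lifts to $U_\eps$. On the first, $\partial$ is the connecting map of $\EE(1)_\eps$, which is cup product with $\eta$ up to sign. By local class field theory, $\inv_v(\partial b')=\pm\eta(\rec_vu_v)$, with a sign independent of $v$. So \eqref{eq:recip} says $h_\eta(P,Q)=0$.
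\end{proof}

\section{The key identity}\label{sec:identity}

Keep the assumption $(*)$. Suppose now that $A$ is CM and that $\eta\ne0$ is algebraic. Let $\chi$ satisfy the conclusion of Proposition~\ref{prop:vanish}, with field $L$, and put $\cA=\Res_{L/\Q}A$. The idempotent $e_\chi\in\Qb[\Gal(L/K)]$ cuts out $W_\chi$ from $V(\cA)$, and the $\chi$-eigenspace from $\cA(\Q)\otimes\Qb=A(L)\otimes\Qb$.

Let $(B,x)$ be attached to $\cA$ by Lemma~\ref{lem:universal}. Fix a polarisation $\mu$ of $B$ over $\Q$. Write $u^\dagger$ for the adjoint of $u\in\End V(B)$ under the Weil pairing of $\mu$.

\begin{theorem}\label{thm:identity}
For all $G_\Q$-equivariant maps $f\colon V(B)\to W_\chi$ and $f'\colon W_\chi\to V(B)$,
\[
(f'cf)^\dagger=-f'cf .
\]
\end{theorem}
\begin{proof}
We have $\cA_{\Qb}=\prod_{\tau\colon L\to\Qb}A^\tau$. Each factor is CM. Each is ordinary at the fixed place, because $A$ is ordinary at all primes above $p$. So $B_{\Qb}$ is also CM and ordinary.

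Let $e_\tau$ be the projector onto $A^\tau$. Since $\eta$ is algebraic, we can form
\[
\tilde c=\sum_\tau c_\tau e_\tau\in\End(\cA_{\Qb})\otimes\Qb .
\]
As $c_\tau$ depends only on $\tau|_K$, this element preserves $W_\chi$ and acts on it as $c$. For $P\in\cA(\Q)\otimes\Qb$ and $Q\in\cA^\vee(\Q)=A^\vee(L)$, formulas \eqref{eq:theta} and \eqref{eq:height} give
\begin{equation}\label{eq:compare}
\theta_\cA(\tilde cP,Q)=\sum_\tau c_\tau\,\theta_{A^\tau}(\tau P,\tau Q)=h_\eta(P,Q)\bmod\cL .
\end{equation}

The assertion is bilinear in $f$ and $f'$. By \eqref{eq:faltings}, it suffices to treat $f\in e_\chi(\Hom_\Q(B,\cA)\otimes\Qb)$ and $f'\in\Hom_\Q(\cA,B)$. Put
\[
P=f(x),\qquad Q=f'^\vee\mu(x),\qquad u=f'\tilde cf\in\End(B_{\Qb})\otimes\Qb .
\]
The point $P$ lies in the $\chi$-eigenspace, so $h_\eta(P,Q)=0$. By \eqref{eq:compare} and \eqref{eq:theta},
\[
0=\theta_\cA(\tilde cfx,f'^\vee\mu x)=\theta_B(ux,\mu x)=\theta_B(x,u^\vee\mu x).
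\]
Theorem~\ref{thm:trans} now gives $u^\vee\mu+\mu u=0$. Since $u^\dagger=\mu^{-1}u^\vee\mu$, this is the claim.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\begin{proof}[Proof of the Main Theorem]
Choose a nonzero algebraic $\eta$. If one exists with $\sum c_\tau\ne0$, choose such a one.

\emph{Reduction to $(*)$.} CM abelian varieties have potentially good reduction \cite{ST}. So there is a finite extension $K'/K$ over which $(*)$ holds and $\rho$ is trivial. The group $\Gamma'=\Gal(K'K_\infty/K')$ is open in $\Gamma$. Every constituent of $W_{\rho,\chi}$ occurs in $\Ind_{K'}^\Q(V(A)\otimes\chi^{-1})$. A nonzero element of $\Z_p[[\Gamma']]$ is nonzero in $\Lambda$, and passing to $K'$ multiplies $\sum c_\tau$ by $[K':K]$. We may therefore assume $(*)$ and $\rho=1$.

Let $\chi$ satisfy the conclusions of Lemma~\ref{lem:c} and Proposition~\ref{prop:vanish}. Let $M\subset W_\chi$ be irreducible, with $r(M)\ge1$. By Lemma~\ref{lem:universal}, $M$ occurs in $V(B)$ with multiplicity $r(M)$.

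\emph{Proof of (1).} Fix an equivariant surjection $f\colon V(B)\to M$, and put $M'=(\ker f)^\perp$. This is an irreducible subrepresentation of $V(B)$, isomorphic to $M^\vee(1)$.

Let $f'\colon M\to V(B)$ be any equivariant injection. Extend it to $W_\chi$ by zero on a stable complement, and put $u=f'cf$. By Lemma~\ref{lem:c}, $u\ne0$. Its image lies in $f'(M)$. By Theorem~\ref{thm:identity},
\[
\operatorname{im}u=\operatorname{im}u^\dagger=(\ker u)^\perp\subset(\ker f)^\perp=M'.
\]
So the irreducible subrepresentations $f'(M)$ and $M'$ meet nontrivially, and hence coincide. Thus every copy of $M$ in $V(B)$ equals $M'$. It follows that $r(M)=1$.

\emph{Proof of (2).} Since $M$ occurs only once in $V(B)$, it does not occur in $\ker f$. So $M'\cap M'^\perp=M'\cap\ker f=0$. The Weil pairing is therefore nondegenerate on $M'\cong M$.

\emph{Proof of (3).} Take $f'$ to be a section of $f$. Then $\operatorname{tr}(c|_M)=\operatorname{tr}u$. Also $\operatorname{tr}u=\operatorname{tr}u^\dagger=-\operatorname{tr}u$. Lemma~\ref{lem:c} gives $\sum c_\tau=0$. By our choice of $\eta$, the same then holds for all algebraic characters.

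The last sentence of the theorem follows from Lemma~\ref{lem:mult}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ell}]
The curve $E$ is potentially ordinary at $p$, because $p$ splits in $k$. The tower has the algebraic character with coefficients $(1,-1)$, and $\chi^j=\chi^{-1}$. Let $\rho$ be an irreducible representation of $G$.

We use the following consequence of Mackey's criterion. Let $U$ be an irreducible representation of $G_K$, isomorphic to neither $U^j$ nor $U^\vee(1)$. Then $\Ind_K^\Q U$ is irreducible, and it can be symplectic only if $U^j\cong U^\vee(1)$.
\begin{itemize}
\item \emph{The case $k=K$.} Here $V(E)=\psi\oplus\psi^j$ over $K$, where $\psi\psi^j$ is the cyclotomic character and $\psi/\psi^j$ has infinite order. For $U=\psi\otimes\rho^\vee\otimes\chi^{-1}$ we have
\[
U^j=\psi^j\otimes(\rho^j)^\vee\otimes\chi,\qquad U^\vee(1)=\psi^j\otimes\rho\otimes\chi .
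\]
Neither is isomorphic to $U$. They are isomorphic to each other exactly when $\rho^j\cong\rho^\vee$. The same holds with $\psi$ and $\psi^j$ exchanged.
\item \emph{The case $k\not\subset F$.} Here $V(E)$ is irreducible over $F$, so $U=V(E)\otimes\rho^\vee\otimes\chi^{-1}$ is irreducible. We have
\[
U^j=V(E)\otimes(\rho^j)^\vee\otimes\chi,\qquad U^\vee(1)=V(E)\otimes\rho\otimes\chi .
\]
Comparing determinants shows that neither is isomorphic to $U$, for almost all $\chi$. Cancelling $\chi$ and applying $\Hom_{G_F}(V(E),\,\cdot\,)$ shows that they are isomorphic exactly when $\rho^j\cong\rho^\vee$.
\end{itemize}
So, with finitely many exceptions, $\rho\otimes\chi$ has multiplicity at most $\delta$ in $E(\Qb)\otimes\Qpb$, and multiplicity zero unless $\rho^j\cong\rho^\vee$. Now sum over the irreducible representations of $\Gal(FK_n/K)=G\times\Gal(K_n/K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:MR}]
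As $G$ has odd order, $K$ is the only quadratic subfield of $F$. So $\delta=1$. The twisted Frobenius--Schur formula \cite{KM} states that
\[
\sum_\rho\epsilon(\rho)\dim\rho=\#\{g\in G:g^j=g^{-1}\}.
\]
Here $\epsilon(\rho)=0$ unless $\rho^j\cong\rho^\vee$. In that case $\epsilon(\rho)$ is $1$ or $-1$ according as the associated bilinear form is symmetric or alternating. Every $\dim\rho$ is odd, so $-1$ does not occur. The map $g\mapsto g(g^j)^{-1}$ is a bijection from $G/G^+$ to the set on the right; surjectivity follows by taking square roots. This gives the upper bound.

Under the further hypotheses, \cite[Theorem~1.1]{MR} applies to $G_n=\Gal(FK_n/K)$. It says that the $p^\infty$-Selmer corank of $E/FK_n$ is at least $[G_n:G_n^+]$. This index equals $[G:G^+]p^n$, because $j$ inverts $\Gal(K_n/K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BD}]
Let $\psi\subset V(A)$ be the line on which $k$ acts through its given embedding. As in Lemma~\ref{lem:mult}, the dimension in question is $r(M)$ for $M=\Ind_K^\Q(\psi\chi^{-1})\subset W_\chi$.

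Choose an embedding $\tau_0$ of $K$ above $\wp$. The tower has an algebraic character with $c_{\tau_0}=1$, $c_{\tau_0j}=-1$ and all other coefficients zero. The $1$-eigenspace of $c$ in $M$ is a line, and it generates $M$ under $G_\Q$. By Lemma~\ref{lem:c}, for almost all $\chi$ every equivariant endomorphism of $M$ preserves this line, and so is a scalar. Since $M$ is semisimple, it is irreducible. The Main Theorem gives $r(M)\le1$.
\end{proof}

\section{Remarks}\label{sec:remarks}

\subsection{The anticyclotomic height over the base field}
Theorem~\ref{thm:trans} also applies at the bottom of the tower. Let $E$, $k$, $K$ and $p$ be as in Corollary~\ref{cor:ell}, and let $\eta$ have coefficients $(1,-1)$. Define $h_\eta$ on $E(K)$ by passing to a field of good reduction and dividing by the degree.

Let $P\in E(\Q)$ and $Q\in E(K)$ be linearly independent over $k$, with $Q^j=-Q$. Then $h_\eta(P,Q)\equiv2\theta_E(P,Q)$ modulo $\cL$. The point $(P,Q)$ generates a dense subgroup of $E^2$, and the map $(x_1,x_2)\mapsto(x_2,0)$ is not antisymmetric. So $h_\eta(P,Q)\notin\cL$. In particular it is transcendental.

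If $k\ne K$, any two such points of infinite order are independent over $k$. Let $r^\pm$ be the ranks of the eigenspaces of $j$ on $E(K)$; both eigenspaces are isotropic. When $\min(r^+,r^-)=1$, it follows that the null space of $h_\eta$ has dimension $|r^+-r^-|$. This is the value conjectured by Mazur and by Bertolini and Darmon; see \cite[\S3]{BeDa}.

\subsection{How general is the method?}
Each hypothesis has one role.
\begin{enumerate}[label=(\alph*)]
\item Ordinary reduction provides the splitting of Lemma~\ref{lem:split} and the local conditions of Section~\ref{sec:vanish}.
\item Complex multiplication makes the differential $\omega_\varphi$ algebraic in the proof of Theorem~\ref{thm:trans}.
\item The Hecke type condition makes the coefficients of $\tilde c$ algebraic.
\end{enumerate}
Because of (c), we do not obtain Mazur's conjecture for all $\Z_p$-extensions of an imaginary quadratic field. For an ordinary CM curve, we show only that a non-anticyclotomic extension with unbounded rank would have a transcendental ratio $c_\tau/c_{\bar\tau}$. We do not know how to exclude such an extension.

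\end{document}
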